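\documentclass{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{mainresult}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\stage}[1]{\smallskip\noindent\emph{#1}}
\let\phi=\varphi

\begin{document}

\title{The coarse Kuratowski theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every connected, finite or locally finite graph with neither $K_5$ nor $K_{3,3}$ as a $K$-fat minor is quasi-isometric to a planar graph, with distortion linear in $K$. This confirms the coarse Kuratowski conjecture of Georgakopoulos and Papasoglu for these graphs. We make no assumption on symmetry, degrees, growth or the cycle space.
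\end{abstract}

\maketitle

\section{Introduction}

A graph $H$ is a \emph{$K$-fat minor} of a graph $G$ if $G$ contains a model of $H$ whose parts keep distance $K$ from each other wherever $H$ does not force them to meet. It is an \emph{asymptotic minor} of $G$ if this holds for every $K$. Asymptotic minors are invariant under quasi-isometries, and a main aim of coarse graph theory \cite{GP} is to learn how much of the geometry of a graph they determine.

Albrechtsen and Hamann \cite{AH} considered locally finite, quasi-transitive graphs whose cycle space is generated by short cycles. They showed that such a graph is quasi-isometric to a tree unless the grid is an asymptotic minor of it. They end with conjectures on the next case, that of graphs quasi-isometric to planar graphs, where MacManus \cite{Mac} had treated finitely presented groups. Behind these questions lies one that involves no symmetry: does Kuratowski's theorem hold at large scale?

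\begin{conj}[Georgakopoulos and Papasoglu \cite{GP}]\label{conj}
For every $K$, the graphs with no $K$-fat $K_5$ or $K_{3,3}$ minor are quasi-isometric to planar graphs, with constants that depend only on $K$.
\end{conj}

The analogous statement holds for $K_3$ \cite{Man,GP}, $K_{2,3}$ \cite{CDNRV,FP}, $K_4$ \cite{AJKW} and $K_{2,t}$ \cite{ADG1}. It fails for general excluded minors \cite{DHIM}, already for $K_6$ and $K_{4,4}$ \cite{ADG2}, and the coarse versions of Menger's theorem and of the grid theorem fail too \cite{NSS,AD}. Conjecture~\ref{conj} has remained open; see \cite{Dav,GM}. The closest earlier result is the theorem of Davies \cite{Dav} and of Chang, Conroy, Tan and Zheng \cite{CCTZ} that string graphs are quasi-isometric to planar graphs. It starts from a drawing in the plane. We construct such a drawing from the excluded fat minors, and obtain the following.

\begin{mainresult}\label{main1}
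There is a constant $c$ with the following property. If $K\ge1$ and $G$ is a connected, finite or locally finite graph with no $K$-fat $K_5$ or $K_{3,3}$ minor, then there is a planar graph $P$ on $V(G)$ such that, for all vertices $u,v$,
\[
\frac{d_G(u,v)}{cK}\le d_P(u,v)\le 162\,d_G(u,v).
\]
\end{mainresult}

\begin{mainresult}\label{main2}
A connected, locally finite graph is quasi-isometric to a planar graph if and only if neither $K_5$ nor $K_{3,3}$ is an asymptotic minor of it.
\end{mainresult}

Section~\ref{sec:pre} fixes our conventions. In Section~\ref{sec:sketch} we state a theorem on drawings, sketch its proof and deduce Theorems~\ref{main1} and~\ref{main2}. Sections~\ref{sec:sides} and~\ref{sec:pic} describe a graph near a subgraph of bounded complexity. In Section~\ref{sec:order} we use this to define canonical cyclic orders. Sections~\ref{sec:step} and~\ref{sec:fence} provide the inductive step, and Section~\ref{sec:proof} completes the proof. Section~\ref{sec:comments} mentions what remains open.

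\section{Preliminaries}\label{sec:pre}

\subsection{Fat minors and contractions}
A \emph{model} of $H$ in a geodesic space consists of connected \emph{branch sets} $V_u$ for $u\in V(H)$ and \emph{branch paths} from $V_u$ to $V_v$ for $uv\in E(H)$. It is \emph{$K$-fat} if any two of these are at distance at least $K$, apart from a branch path and a branch set incident with it.

Throughout, $X$ is a finite connected graph with edges of length at most $1$, viewed as a geodesic space with metric $d$, that has no $1$-fat model of $K_5$ or $K_{3,3}$. We subdivide $X$ whenever convenient, so that all sets we consider are subgraphs. We write $N_s(U)$ for the $s$-neighbourhood of $U$.

The \emph{height} of a point $x$ over a set $F$ is $d(x,F)$. A \emph{leg} of $x$ is a shortest path from $x$ to $F$, and its end in $F$ is a \emph{foot}. The feet of a component of $\{d(\cdot,F)\ge s\}$ are the feet of its boundary points.

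A \emph{contraction} of $X$ arises by collapsing disjoint connected subgraphs, called \emph{blobs}, to points. The quotient map is $1$-Lipschitz, and connected sets have connected preimages. Hence contractions also have no $1$-fat $K_5$ or $K_{3,3}$, and Sections~\ref{sec:sides} and~\ref{sec:pic} apply to them.

\subsection{Constants}
We write $a\ll b$ if $b/a$ is a sufficiently large absolute constant, and fix
\[
1\ll L\ll\kappa\ll t\ll\rho\ll\sigma\ll\ell\ll\Lambda,\qquad r:=10\sigma .
\]
From Section~\ref{sec:order} on there are also parameters $M\ge\Lambda$ and $R=R(M)\gg M$. The constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute and independent of all these scales. The letter $c$ denotes a large constant of this kind, which may change from line to line.

\subsection{Good subgraphs}
A subgraph $J$ is \emph{$(\lambda,s)$-good} if $d_J(x,y)\le\lambda d(x,y)$ for all $x,y\in J$ with $d(x,y)\le s$. It is \emph{$s$-good} if it is $(O(1),\Omega(s))$-good. The next lemma is a local form of \cite[Lemma~4.3]{ADEFJKW}.

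\begin{lem}\label{attach}
Let $J$ and $P$ be $(\lambda,s)$-good and at distance $s'\in(0,s]$, and let $Q$ be a shortest path between them. Then $J\cup Q\cup P$ is $(2\lambda+1,s'/2)$-good. If $P$ is a point, the union is $(2\lambda+1,s/2)$-good.
\end{lem}

\begin{proof}
Let $p$ be the end of $Q$ in $J$. For $x\in Q$ and $y\in J$ we have $d(x,p)\le d(x,y)$ and $d(p,y)\le2d(x,y)$. The same holds at the other end.
\end{proof}

To \emph{attach} a path to an $s$-good graph $J$, we follow it until its distance from $J$ drops to a small fixed multiple of $s$, and finish with a shortest path to $J$. If the path is $s$-good, so is the result. A concatenation of $O(1)$ good paths is attached piece by piece, beginning with the piece that ends in $J$. An arbitrary path is attached after contracting the part that we followed to a blob. A path between two distant parts of $J$ is attached at both ends. We only ever make $O(1)$ attachments in a row.

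\subsection{Conflicts on a circle}
Let $Z$ be a circle, or a cyclically ordered set, with a pseudometric. Let $\delta(p,q)$ be the smaller of the diameters of the two arcs between $p$ and $q$. This is again a pseudometric, and distances in this subsection refer to it. Two finite sets $U,V\subseteq Z$ \emph{$s$-conflict} if one of the following holds.
\begin{itemize}
\item There are four points, pairwise more than $s$ apart, that lie alternately in $U$ and $V$.
\item There are three arcs, pairwise more than $s$ apart, each of which meets both $U$ and $V$.
\end{itemize}
A \emph{gap} of $U$ is a closed arc between consecutive points of $U$.

\begin{lem}\label{gap}
If $U$ and $V$ lie within distance $s$ of two arcs with disjoint interiors, respectively, then they do not $2s$-conflict. If they do not $s$-conflict, then $V$ lies within distance $30s$ of a gap of $U$.
\end{lem}

\begin{proof}
For the first assertion we may take the arcs to be complementary. Moving four alternating points into them would preserve their order. Of three arcs meeting both sets, two would come within $s$ of the same common endpoint.

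For the second assertion, suppose first that some $v\in V$ is more than $3s$ from $U$. A point of $V$ more than $10s$ from the gap containing $v$ would give a conflict. So assume $V\subseteq N_{3s}(U)$. Three points of $V$ pairwise more than $8s$ apart would give a conflict, so $V\subseteq N_{8s}(\{v_1,v_2\})$ for some $v_1,v_2\in V$. We may assume $\delta(v_1,v_2)>10s$. On one of the two arcs between them, all points of $U$ are within $s$ of $v_1$ or $v_2$. Hence some gap comes within $s$ of both.
\end{proof}

\begin{lem}\label{cut}
Let $\cU_1,\cU_2$ be finite families such that no member of one $s$-conflicts with a member of the other, and let $U_i\in\cU_i$. Then $Z$ can be cut into two arcs $I_1,I_2$ such that every member lies within $O(s)$ of one of them, and $U_i$ lies within $O(s)$ of $I_i$.
\end{lem}

\begin{proof}
Within each family, merge sets that $cs$-conflict for as long as possible. By Lemma~\ref{gap}, two such sets cannot lie within $cs/2$ of different gaps of a third set. So every merged set of the first family is within $30s$ of a gap of every member of $\cU_2$. By Lemma~\ref{gap}, every member of $\cU_2$ is then within $1800s$ of a gap of every merged set of the first family. The same follows for the merged sets of the second family. Thus no two merged sets $cs$-conflict. Take for $I_2$ a gap of the merged set containing $U_1$ near which $U_2$ lies.
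\end{proof}

\section{Drawings and a sketch of the proof}\label{sec:sketch}

\subsection{Drawings}
All maps to surfaces are piecewise linear. Two points \emph{collide} under a map if they have the same image.

\begin{thm}\label{draw}
There is a map from $X$ to the sphere under which the distance between colliding points is bounded by an absolute constant.
\end{thm}

\subsection{Sketch of the proof}
As in the planarity test of \cite{DMP}, we enlarge a subgraph $F$ path by path and draw each component $B$ of $X-N_r(F)$ in its own disc. Each step determines the cyclic order around $B$ only up to a bounded error. The number of steps is unbounded, so we must keep these errors from adding up.

To this end we keep the outside of $B$ coarsely $2$-connected. The order around $B$ then has a definition that does not refer to earlier steps (Section~\ref{sec:order}). Every step starts from this order, and we show that the orders it passes on agree with those defined in the same way for the smaller components (Section~\ref{sec:step}). Such statements concern boundedly many points at a time. They can therefore be checked on subgraphs of bounded complexity, for which we prove a coarse form of Tutte's criterion \cite{Tut59} on overlapping bridges (Sections~\ref{sec:sides} and~\ref{sec:pic}).

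There need not be a good path through $B$ between distant points of $F$. In that case we add one or two paths with a free end. They separate $B$ in such a way that each side provides the $2$-connectivity that the other side needs (Section~\ref{sec:fence}).

\subsection{Proof of the main results given Theorem~\ref{draw}}
A \emph{string graph} is an intersection graph of path-connected subsets of the plane.

\begin{thm}[Davies \cite{Dav}]\label{string}
For every finite string graph $S$ there is a planar graph $P$ on $V(S)$ with $d_S/23660800\le d_P\le162\,d_S$.
\end{thm}

\begin{proof}[Proof of Theorems~\ref{main1} and~\ref{main2}]
Let $G$ be finite. Give its edges length $1/(K+2)$ and apply Theorem~\ref{draw}. Represent each vertex by the image of the union of its incident edges. The resulting string graph $S$ contains $G$, and its edges join vertices at $G$-distance $O(K)$. Now apply Theorem~\ref{string}.

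If $G$ is infinite and locally finite, let $G_n$ arise by contracting each component outside the ball of radius $n$ around a fixed vertex. The finite case gives planar graphs $P_n$ on $V(G_n)$ whose edges join vertices at distance at most $cK$. A subsequence converges on every finite vertex set. The limit is countable with planar finite subgraphs, so it is planar, and it satisfies both inequalities.

Theorem~\ref{main2} follows, because asymptotic minors are invariant under quasi-isometries \cite{GP}.
\end{proof}

\section{The two sides of a good cycle}\label{sec:sides}

Let $C$ be an $L$-good cycle with its intrinsic metric, and let $h$ be the height over $C$. Two connected sets $U,V$ \emph{$e$-overlap} on $C$ if there are $k\in\{3,4\}$ disjoint arcs of $C$, and paths from $U$ and $V$ to these arcs, called \emph{attachments}, with the following properties.
\begin{itemize}
\item If $k=4$, each arc receives one attachment, alternately from $U$ and from $V$. If $k=3$, each arc receives one from $U$ and one from $V$.
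\item The sets $U,V,C$ are pairwise at least $e$ apart. Each attachment is at distance at least $e$ from the other of the two sets, from the attachments to other arcs, and from $C$ outside its own arc.
\end{itemize}
For example, let $e\le s\ll L$. Two components of $\{h\ge s\}$ that are at least $2e$ apart and whose feet $cs$-conflict $e$-overlap, with legs as attachments.

\begin{lem}\label{loop}
There is $e_0=O(1)$ such that $e_0$-overlapping sets lie in different components of $\{h\ge10\}$.
\end{lem}

\begin{proof}
Reroute each attachment so that it reaches its last point at distance $1$ from its own set by a shortest path, and follows a leg from its first point of height $5$. Let $U^+,V^+$ be $U,V$ with their attachments down to height $5$. Suppose that a path of height at least $10$ joins $U$ to $V$.

If $d(U^+,V^+)\ge4$, take as branch sets $U^+$, $V^+$ and the slightly shortened arcs together with the legs below height $4$. With the path from $U$ to $V$ they form a $1$-fat $K_{3,3}$ if $k=4$, and a $1$-fat $K_5$ if $k=3$.

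Otherwise $k=3$, and the two attachments to one arc come within distance $4$ before they drop below height $5$. Let $W$ consist of their parts between distance $1$ from $U$ or $V$ and height $5$, and a shortest path between these parts. Join a lowest point of $W$ to that arc by a leg. We obtain a $1$-fat $K_{3,3}$. One class consists of $U$, $V$ and that arc. The other consists of $W$ and the two remaining arcs with their attachments.
\end{proof}

An \emph{$e$-side function} of $C$ is a locally constant function $\{h\ge e\}\to\{0,1\}$ that takes different values on any two $e$-overlapping sets. A \emph{side function} is an $O(1)$-side function.

\begin{lem}\label{side}
Every $L$-good cycle has a side function.
\end{lem}

\begin{proof}
Choose constants $e_0\ll h_0\ll s\ll s_1\ll s_2\ll s_3$. A \emph{bridge} is a component of $\{h\ge h_0\}$, and we identify it with its set of feet. Join two bridges by an edge if they $s$-conflict. The edge is \emph{even} if they lie in the same component of $\{h\ge10\}$, and \emph{odd} otherwise. By Lemma~\ref{loop}, the ends of an even edge are less than $2e_0$ apart.

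Sets that $cs_3$-overlap lie in bridges that $s_3$-conflict and form an odd edge. So it suffices to prove that every cycle of $s_3$-conflicts is even, meaning that it has an even number of odd edges. Call a closed walk \emph{sparse} if every arc of length $s$ meets at most $100$ of its bridges.

\stage{Sparse closed walks are even.}
For each bridge of the walk select a maximal $s/10$-separated set of feet, with legs. By sparseness, the selected feet can be grouped into arcs of length at most $s/10$ that are $\Omega(s)$ apart. Give each such arc $a$ a level $h_a$, initially $h_0$, and include in each bridge its selected legs to $a$ down to height $h_a$.

We now merge nearby sets, an idea also used in \cite{Mackay}. As long as two of our sets are less than $2e_0$ apart, join them by a shortest path. If this path is within $10h_0$ of an arc $a$, lower $h_a$ by $2e_0$. A connected union of $k$ added paths meets $k+1$ of the bridges, all with feet within $O(h_0+ke_0)$ of each other. By sparseness and induction, $k<100$. Likewise each $h_a$ is lowered $O(1)$ times. So all heights stay above $h_0-O(e_0)>10$.

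At the end, the sets are $2e_0$ apart and have height at least $h_a$ near $a$. Even edges have both ends in one set, and odd edges have their ends in different sets. For each set and each arc $a$ in which it has a selected foot, use the next unit segment of one such leg as a branch path, and add the rest of that leg to $a$. This gives a $1$-fat model of a cycle together with one further vertex for each set. By Wagner's theorem this graph is planar. The ends of an odd edge conflict, so they lie on different sides of the cycle. Hence the walk is even.

\stage{Reduction to sparse walks.}
Suppose that some cycle of $s_3$-conflicts is odd. Take a shortest path $U_0\dots U_n$ of $s_3$-conflicts whose ends $s_1$-conflict and which forms an odd cycle with the edge $U_0U_n$. Every other $s_1$-conflict $U_iU_j$ then has the parity of the subpath from $U_i$ to $U_j$.

Let $i<n$ be maximal such that $U_i$ $s_2$-conflicts with $U_0$. Let $j\ge i$ be minimal such that $U_j$ $s_2$-conflicts with $U_n$. The cycle $U_0U_i\dots U_jU_n$ is odd, so it is not sparse, and $j-i>3$. Call the bridges strictly between $U_i$ and $U_j$ \emph{inner}. By Lemma~\ref{gap}, each of them lies within $30s_2$ of a gap $G_0$ of $U_0$ and of a gap $G_n$ of $U_n$. Consecutive inner bridges $s_3$-conflict, so these gaps are unique and the same for all of them.

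The set $N_{30s_2}(G_0)\cap N_{30s_2}(G_n)$ is an arc $I$, or consists of two arcs $I,I'$ at distance at least $s_3/2$. In the second case one of them, say $I'$, has length $O(s_2)$, since otherwise $U_0$ and $U_n$ would lie in disjoint arcs. An inner bridge that meets $I'$ also meets $I$, and it $s$-conflicts with $U_0$ or $U_n$. Indeed, otherwise $N_{30s}(G_0)\cap N_{30s}(G_n)$ meets both $I$ and $I'$. Then $U_0\subseteq N_{60s}(G_n)$, although $U_0$ and $U_n$ $s_1$-conflict.

Split our odd cycle along these $s$-conflicts. We obtain an odd cycle that consists of one or both of $U_0,U_n$ and a subpath $U_k\dots U_l$. The interior bridges of this subpath lie in $I$, and each of its ends meets $I'$ or is $U_i$ or $U_j$. We may assume $l-k\ge2$. It remains to replace the subpath by a sparse walk of $s_1$-conflicts that avoids the edge $U_0U_n$.

The convex hulls in $I$ of $U_{k+1},\dots,U_{l-1}$ cover an interval $[\alpha,\omega]$, and each subinterval of length $s_3$ lies in one of them. We thin them out in two passes, as in \cite{NSS}. Going right from $\alpha$, always choose the hull that reaches furthest among those containing the $s_3/2$-neighbourhood of the current right end. Then go left through the chosen hulls in the same way, with $s_3/4$. In the resulting sequence, consecutive left ends and consecutive right ends are at least $s_3/4$ apart, and consecutive hulls share an interval of that length. So consecutive bridges $s_1$-conflict. Every point lies in at most ten hulls, and every point of $[\alpha+s_3,\omega-s_3]$ lies in one with margin $s_3/8$.

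Since $U_k$ $s_3$-conflicts with $U_{k+1}$, it has a foot in the last interval. Let $V$ be a bridge of our sequence that covers this foot with margin. If $U_k$ meets $I'$, then it $s_1$-conflicts with $V$. If $U_k=U_i$ does not $s_1$-conflict with $V$, then $U_i$ lies within $s_1$ of the hull of $V$. In that case $V$ $s_1$-conflicts with $U_0$, since otherwise $U_i\subseteq N_{31s_1}(G_0)$, and we use the walk $U_iU_0V$. The end $U_l$ is symmetric. We have found a sparse odd closed walk, a contradiction.
\end{proof}

\section{Pictures of frames}\label{sec:pic}

A \emph{frame} is a $2$-connected $L$-good subgraph that is a subdivision of a graph with $O(1)$ edges, each subdivided edge, or \emph{branch}, having length $\Omega(L)$. Every $2$-connected subgraph of a frame is a frame. Contracting connected subgraphs of a good graph keeps it good, so we can always get rid of short branches by contracting them.

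Let $J$ be a frame, with height $h$. A \emph{picture} of $J$ is a map $\phi$ from the whole space to the sphere that is injective on $J$, such that colliding points are $O(1)$ apart or lie in the same component of $\{h\ge10\}$. It is also a picture of every subframe, and remains so if we expand blobs at distance $\Omega(L)$ from that subframe.

\begin{lem}\label{jordan}
For every picture $\phi$ of $J$ and every cycle $C\subseteq J$, the two sides of $\phi(C)$ define a side function of $C$.
\end{lem}

\begin{proof}
Let $U,V$ $e$-overlap for a large constant $e$, and let their attachments follow legs from height $10$ over $C$. By Lemma~\ref{loop}, $U$ with its attachment to one arc does not collide with $V$ and its attachment to another arc. Attachments collide with $C$ only in their own arcs. Suppose that $U$ and $V$ are mapped to the same side. For $k=4$ we get two disjoint curves in a disc with alternating ends. For $k=3$ we add a vertex on the other side and get a drawing of $K_{3,3}$ in which independent edges are disjoint. This contradicts the Hanani--Tutte theorem \cite{Tut70}.
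\end{proof}

\begin{lem}\label{pic}
Every frame has a picture. Moreover, let $\phi_0$ be a picture of a frame $J_0$, and let the frame $J$ arise from $J_0$ by attachments and by contracting short branches. Then $J$ has a picture that extends the embedding of $J_0$ and keeps every point at distance at least $L$ from $J_0$ in its face of $J_0$.
\end{lem}

\begin{proof}
A \emph{chart} of $J$ consists of an embedding of $J$ in the sphere and a locally constant assignment of faces to the points of $\{h\ge e\}$, where $e=O(1)$. We require that the feet of each component lie within $O(e)$ of the boundary cycle of its face, and that no two sets assigned to a face $e$-overlap on its boundary cycle.

A cycle has a chart by Lemma~\ref{side}, and a picture gives a chart by Lemma~\ref{jordan}. Charts pass to the contractions in the statement, because overlapping sets lift to overlapping sets. So it suffices to turn charts into pictures and to extend charts along an ear decomposition.

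\stage{From a chart to a picture.}
Map the vertices of $\{h\le3e\}$ to their feet and its edges to shortest paths in $J$. Colour each component of $\{h\ge3e\}$ by the component of $\{h\ge2e\}$ that contains it. Components of different colours in one face do not $ce$-conflict on its boundary. We map each component to a point of its face, except for short segments at its boundary points, which become curves to their feet. This can be done so that curves of different colours meet only if their feet are $O(e)$ apart. Indeed, if there are two colours, cut the face in two by Lemma~\ref{cut} and draw the two subfamilies by induction, each with its feet in their original order. Restoring the joint order along the boundary only requires crossings between curves with nearby feet.

\stage{Adding an ear.}
Let $P$ be an ear with ends $u,v$. Its middle part is assigned to one face, and $u,v$ lie on the boundary $Z$ of that face because branches are long. Let $Z_1,Z_2$ be the two $u$--$v$ paths in $Z$, and let face $i$ be the new face bounded by $C_i=P\cup Z_i$. Fix a side function of $C_1$ and constants $e\ll e_1\ll e_2\ll e_3\ll e_4$.

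Consider the components at height at least $e_1$ over the new frame that lie in the old face. Such a component \emph{reaches} $P$ or $Z_i$ if it has a foot there at distance at least $e_2$ from $u$ and $v$. It is \emph{neutral} if all its feet are within $e_3$ of $\{u,v\}$. No component reaches both $Z_1$ and $Z_2$, as it would overlap the middle of $P$ on $Z$.

Put a non-neutral component into face $i$ if it reaches $Z_i$. If it reaches only $P$, put it into face $2$ exactly if it is on the same side of $C_1$ as $Z_2$. This last rule then holds for every non-neutral component that reaches $P$: one that reaches $Z_2$ is connected to it, and one that reaches $Z_1$ overlaps it. Put a neutral component into a face $i$ in which no subset of it $e_4$-overlaps on $C_i$ with a subset of a non-neutral component. Such a face exists. Otherwise there are components joining $P$ to $Z_1$ and to $Z_2$, far from the neutral one by Lemma~\ref{loop}, and with a subpath of $P$ they overlap it on $Z$.

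Suppose that two sets in face $i$ $e_4$-overlap on $C_i$. By Lemma~\ref{loop} they lie in components $U,V$ that are at least $e_1$ apart, and neither is neutral. Their feet conflict in $k$ arcs, which we take minimal. Let $f$ of the points $u,v$ be more than $ce_2$ from all these arcs. Among the arcs that are more than $ce_2$ from $u$ and $v$, let $p$ lie on $P$ and $z$ on $Z_i$.

If $p\le f$, extending legs along $P$ to its ends gives an overlap on $Z$. So $p>f$. If both components reach $P$, they are on the same side of $C_1$. Then $i=2$, and $z>f$, since otherwise extending legs along $Z_2$ gives an overlap on $C_1$. This forces $k=4$, $f=0$ and $p=z=1$. The same values are forced if one component does not reach $P$.

So one component, say $U$, has feet near both $u$ and $v$, while $V$ has feet far from them on $P$ and on $Z_i$. As $U$ is not neutral, it has a further foot on $Z_i$ or $P$. In the first case it overlaps on $Z$ with the union of $V$ and the middle of $P$. In the second case $i=2$, and it overlaps on $C_1$ with the union of $V$ and the middle of $Z_2$. Both are impossible.
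\end{proof}

\section{Canonical cyclic orders}\label{sec:order}

Let $B\subseteq X$ be connected, $f=d(\cdot,B)$ and $A_B=\{f\ge2\sigma\}$. A \emph{stem} is a path of length $2\sigma$ from $B$ to $A_B$, and its midpoint is its \emph{port}. Distances between stems are measured between their ports. The \emph{band} is $\{|f-\sigma|\le L\}$, and `above' means `closer to $B$'. A finite set $\cS$ of stems is \emph{rooted} if the following hold.
\begin{enumerate}[label=(R\arabic*)]
\item For every point $z$, the lower ends of the stems at distance more than $10M$ from $z$ lie in one component of $A_B-N_\rho(z)$.
\item Any two lower ends are joined in $A_B$ by a concatenation of $O(1)$ $L$-good paths.
\end{enumerate}
In this section $\cS$ is rooted.

\subsection{Samples and gates}
A \emph{sample} is an $L$-good graph with $O(1)$ branches, in a contraction whose blobs lie above the band, with the following properties. It meets the band exactly in the segments of two or more stems of $\cS$, and its parts above and below the band are connected. A \emph{gate} is a sample that is a cycle.

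Any $O(1)$ stems that are pairwise $10L$ apart lie in a sample: start with their segments in $\{|f-\sigma|\le2L\}$, attach the upper ends to each other through $B$, and attach the lower ends using (R2). Samples are extended by further stems in the same way. The segments form a bond. So after we contract short branches they lie in one block, which is a frame. A picture of this frame orders them cyclically, and we call the result a \emph{sample order}.

\begin{lem}\label{gate}
Let $x,x',y,z\in\cS$ with $d(\{x,x'\},\{y,z\})>50M$. Whether a side function of a gate through $y$ and $z$ separates the ports of $x$ and $x'$ depends neither on the gate nor on the side function.
\end{lem}

\begin{proof}
\stage{The side function.}
Let $C$ be a gate. Here we also allow $O(1)$ further blobs of diameter at most $L/10$, provided that $C$ remains a good cycle at distance $\Omega(L)$ from the two ports. Take two $e$-side functions, and consider the components at height at least $3e$ over $C$. Two such components whose feet $ce$-conflict either overlap or are less than $2e$ apart. In both cases the sum modulo $2$ of the side functions takes the same value on them.

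If this sum differs on the two ports, Lemma~\ref{cut} gives $p,q\in C$ whose $O(e)$-neighbourhoods together separate the port of $x$ from that of $x'$. They also separate the two arcs of $C-\{p,q\}$ from each other. The ports are joined through $B$ and through $A_B$, so one of the points, say $p$, is above the ports and $q$ is below them. By (R1), $q$ is within $11M$ of $x$ or $x'$. It is therefore far from $y$ and $z$, and (R1) joins the ports of $y$ and $z$ while avoiding both neighbourhoods. But these ports lie in different arcs of $C-\{p,q\}$, a contradiction.

\stage{Contractions.}
Suppose that we contract a further admissible set that meets $C$ in an arc, and that the image of $C$ is good. Contract it gradually, starting with the arc. The cycle stays uniformly good. A side function after a small contraction pulls back to a side function before it. By the first part, the answer never changes.

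In particular we may contract all of $\{f\le\sigma-L\}$. So the answer does not depend on the upper part of the gate.

\stage{The lower part.}
Let two gates have the same upper part, and let $P,P'$ be their lower paths from the port of $y$ to that of $z$. Let $s$ be a sufficiently small multiple of $L$. Among the pairs of vertices $(u,v)\in P'\times P$ with $d(u,v)\le s$, consider those for which no other such pair has its first vertex at least as early and its second at least as late. For each of them, follow $P'$ to $u$, a shortest path to $v$, and then $P$. By Lemma~\ref{attach} this gives a sequence of uniformly good paths that leads from $P$ to $P'$.

Consider consecutive pairs $(u,v)$ and $(u',v')$. Every pair at distance at most $s$ in $P'u'\times vP$ involves $v$ or $u'$. Contract the $O(s)$-neighbourhoods of the two connecting paths within the union of the two cycles. If these come near each other, the cycles differ only in short paths, which we contract as well, and the cycles become equal. Otherwise their union becomes a frame with three branches. The third cycle of this frame stays away from the path that joins the ports of $x$ and $x'$ through $B$. In a picture it therefore does not separate them, and by Lemma~\ref{jordan} the other two cycles give the same answer.
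\end{proof}

We say that $y,z$ \emph{separate} $x,x'$ if the answer in Lemma~\ref{gate} is positive. Stems less than $10L$ apart are declared to separate nothing. There is a gate that stays within $L$ of $B\cup A_B\cup y\cup z$. Hence the relation does not change if $x$ is replaced by a stem less than $\sigma/2$ away. A sample through all four stems now shows that the relation is symmetric in the two pairs. So any of the four stems may be replaced in this way.

A cyclic order on a subset of $\cS$ is \emph{$s$-faithful} if two pairs at distance more than $s$ alternate in it exactly when they separate each other. It is \emph{faithful} if $s=O(M)$. By Lemmas~\ref{jordan} and~\ref{gate}, sample orders are faithful. Any $O(1)$ stems have a faithful order: take a sample through a maximal $10L$-separated subset, and put every other stem next to one that is near it. We use this convention whenever we add stems to a sample.

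\subsection{Uniqueness and existence}

\begin{lem}\label{close}
Suppose that two cyclic orders on a finite pseudometric space agree on which pairs at distance more than $s$ alternate. Define $\delta$ from the first order. Then the second order or its reverse can be turned into the first by swapping neighbours at $\delta$-distance $O(s)$.
\end{lem}

\begin{proof}
First let there be $O(1)$ points. Cut both orders open, and let $g(xy)\in\mathbb F_2$ record whether they order $x$ and $y$ differently. The sum of $g$ along a triangle records whether its orientations differ. The sum along a $4$-cycle $xyx'z$ records whether the orders disagree on the alternation of $\{x,x'\}$ and $\{y,z\}$. Adding a coboundary to $g$ changes no such sum, and reversing one order adds $1$ to $g$.

Divide the points into clusters of diameter $O(s)$ that are more than $s$ apart. On the complete multipartite graph defined by the clusters, $g$ sums to zero on all $4$-cycles, so it has the same sum on all triangles. We may thus assume that $g$ vanishes between different clusters.

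Let $x,y$ lie in one cluster, with $\delta(x,y)>cs$. They alternate in the first order with two points $w,w'$ outside that cluster. If there are at least three clusters, we can choose $w,w'$ in different ones. Then both orders orient $xww'$ and $yww'$ alike, so $g(xy)=0$. If there are two clusters, then $\{x,y\}$ and $\{w,w'\}$ alternate in both orders, so $g(xy)=g(ww')$. Any two such pairs are linked by a sequence of alternating pairs, so this value is constant. We make it zero by reversing and adding the coboundary of a cluster. Thus $g$ vanishes on all pairs with $\delta>cs$.

In general, apply this to bounded subsets together with \emph{witnesses}, by which we mean points that realise the diameters of the arcs between their elements. Normalise the orientation on one triple with $\delta$-distances above $cs$, if there is one. The two orders then agree on all such triples, and on the alternation of pairs at $\delta$-distance above $cs$. Fix a point $p$. In both orders, the points within $\delta$-distance $cs$ of $p$ can be moved next to $p$ by permitted swaps. After cutting at $p$, the two linear orders differ only on pairs with $\delta=O(s)$, and we sort one into the other.
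\end{proof}

\begin{lem}\label{order}
The set $\cS$ has a faithful order.
\end{lem}

\begin{proof}
Let $\delta_B(x,y)$ be the maximum of $d(x,y)$ and the distances from $\{x,y\}$ to the pairs that $x,y$ separate. In a faithful order on a set that contains a pair attaining this maximum, $\delta(x,y)$ equals $\delta_B(x,y)$ up to a constant factor and an additive $O(M)$.

Take a maximal set of stems with pairwise $\delta_B>cM$. By Lemma~\ref{close}, any four or five of them receive the same order, up to reversal, in all faithful orders of bounded sets containing those pairs. The axioms for an unoriented cyclic order involve at most five points, so these orders come from a single one. Put every other stem next to a chosen stem within $\delta_B$-distance $cM$. Faithfulness for four given stems is checked in a faithful order on them, their four chosen stems and the corresponding pairs.
\end{proof}

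\section{The inductive step}\label{sec:step}

\subsection{Statement}
Let $h$ be the height over a set $F$, and let $B$ be a component of $\{h\ge r\}$. The \emph{stems of $B$} are from now on the initial segments of the legs of its boundary points. Let $B^\circ$ be $B$ together with a copy of the upper half of each stem.

Fix a pseudometric $d'\le d$ and a number $D\gg R$. We call $B$ \emph{drawable} if $B^\circ$ has a map to a disc that sends the ports to the boundary in a $c_0M$-faithful order, such that colliding points satisfy
\begin{equation}\label{bound}
d'(x,y)\le D+2\min\{h(x),\ell\}+2\min\{h(y),\ell\}.
\end{equation}
The absolute constant $c_0$ is fixed in Section~\ref{sec:cutdisc}.

Let $F'\supseteq F$, with height $h'$. The components of $\{h'\ge r\}$ in $B$ are the \emph{children} of $B$. A \emph{step} from $F$ to $F'$ is given by a graph $J$ that is empty or is a $2$-connected sample for $B$, with short branches contracted. Its part above the ports consists of a graph $T$, blobs in $\{h'\ge9\ell\}$, and legs over $F'$ that start at these blobs and may merge. Those that end in $T$ are \emph{ties}. Those that run into stems are \emph{anchors}. We require (S1)--(S4) below.
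\begin{enumerate}[label=(S\arabic*)]
\item $T\subseteq N_r(F')$ is $\rho$-good and has no cycle shorter than $\rho$. Each of its components contains a port.
\item Every point of $F'\cap B$ is joined in $F'$ to $T\cup\partial B$ by a path of length $O(R)$, and of length $O(\ell)$ if $J$ has blobs.
\end{enumerate}

Let $B^*$ be the part of $B^\circ$ at distance at least $t$ from $T$. Its \emph{terminals} are its ports and its points at distance exactly $t$ from $T$. Each vertex of $B^*$ with $h'\le\ell$ gets a \emph{tail}. The tail follows a leg over $F'$ and then the path from (S2), turns into a stem as soon as it meets $\partial B$, and stops at its first terminal. Vertices on stems just follow their stem. A \emph{chord} consists of final segments of two tails whose initial points are joined by a path of length at most $\kappa$, its \emph{link}.
\begin{enumerate}[label=(S\arabic*),start=3]
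\item If $J$ has blobs, it has twenty anchors, pairwise $\Lambda$ apart, any two of which suffice for $2$-connectivity. Each tie ends in a subtree of $T$ of diameter $O(\ell)$ whose contraction leaves $J$ $2$-connected. Every tail or chord that comes within $t$ of the tie has its terminals at that subtree.
\item If $J\ne\emptyset$, then either all stems of $B$ are within $O(M)$ of each other, or $J$ has two stems at distance at least $R/2$. In the latter case any two anchors give such stems.
\end{enumerate}
We also allow a \emph{first step} in which $B=X$, there are no stems, and $F'=J=T$ is a long $\rho$-good cycle. In that case the disc is replaced by the sphere.

\begin{prop}\label{step}
Given a step, suppose that the stems of $B$, and those of each child, are rooted. Suppose that this remains true if a child is replaced by a component of $\{h'\ge s\}$ in it, where $r\le s\le\ell$. If all children are drawable, then so is $B$.
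\end{prop}

The rest of this section proves Proposition~\ref{step}. A \emph{body} is a component of $\{h'\ge\ell\}$ in $B$, and a \emph{class} is a component of $\{h'\ge\ell-40\kappa\}$ in $B$.

\subsection{The cut disc}\label{sec:cutdisc}
Fix a picture $\phi$ of $J$. We may extend $J$ to a sample through any $O(1)$ further stems, and extend $\phi$ by Lemma~\ref{pic}. In the resulting sample order, each stem whose port is at least $t$ from $J$ lies between the two stems of $J$ that bound its face.

Take a faithful order of all stems from Lemma~\ref{order}. By Lemma~\ref{close}, it differs from each of these sample orders, taken with witnesses, by swaps at $\delta$-distance $O(M)$. By (S4), the same orientation works for all of them. So by moving each stem a $\delta$-distance $O(M)$, we obtain a faithful order $Z$ with the following properties. The stems of $J$ are ordered as in $\phi$. Stems with ports within $t$ of one of them are next to it. Every other stem lies in the interval given by its face. If $J=\emptyset$, let $Z$ be the order from Lemma~\ref{order}. This fixes $c_0$.

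Put the ports on the boundary of a disc in the order $Z$, draw $T$ in the disc as in $\phi$, and cut along $T$. By (S1) we obtain one or more discs. Every terminal has a position on their boundary. For a terminal near $T$, this is where the image under $\phi$ of a shortest path to $T$ first meets $\phi(T)$, on the side from which it arrives. The picture shows that the terminals of a component of $B^*$, or of a chord, all belong to the same disc. We treat one disc at a time. Let $Z^*$ be its boundary, and define $\delta$ on $Z^*$ from the distances in $X$.

Two observations will be used repeatedly. First, extend $J$ to a sample that contains some terminal ports with witnesses, and the paths from some other terminals to $T$. We may delete all but two anchors beforehand. A picture extending $\phi$ then places these terminals around the cut disc in an order that differs from $Z^*$ only by swaps at $\delta$-distance $O(M)$. This follows from Lemma~\ref{close} and (S4), because Lemma~\ref{pic} preserves faces.

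Second, a tail or chord that comes near a tie has its terminals at $\delta$-distance $O(\ell)$ from the foot of the tie. Indeed, it ends in faces incident with ties at the subtree from (S3), and the boundary of each face meets that subtree in a connected set.

\subsection{There are no obstructions}

\begin{lem}\label{obst}
Neither of the following exists.
\begin{enumerate}[label=\rm(\roman*)]
\item Two sets at distance at least $\kappa/2$, each of which is a chord or a connected subset of a class together with two tails, whose four terminals alternate and have pairwise $\delta$-distance more than $cR$. If both sets come from classes, the classes are different.
\item Two bodies in different classes, and three arcs at pairwise $\delta$-distance more than $cR$, with a tail from each body to each arc, such that tails to different arcs are at least $\kappa/2$ apart.
\end{enumerate}
\end{lem}

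\begin{proof}
Delete the anchors that come within $\ell$ of a tail involved. If a tail comes within $\kappa/10$ of a tie, redirect it down that tie. By the second observation this moves its terminal by $O(\ell)$, and it does not happen to a chord. The link of a chord whose terminals are both ports lies well above the band, because ports less than $\sigma/2$ apart have $\delta_B=O(M)$.

Now extend $J$ to a sample. Add the stems of the terminal ports and the shortest paths from the other terminals to $T$. Attach the tails, then paths that connect them within each of the two sets, and finally the witnesses. Since $L\ll\kappa$, this creates no contact between parts that were $\kappa/2$ apart. In (ii), two tails to the same arc may merge. A set that comes near a blob, or near the upper part of a tie or anchor, is attached there and may use that blob for its own connection. The other set is then not near this part of $J$, as it is a chord or belongs to another class.

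Take a picture that extends $\phi$, and apply the first observation. In (i) we get two disjoint paths in the cut disc with alternating ends. In (ii) we get two disjoint connected sets, each joined to three separated parts of the boundary, which is impossible as $K_{3,3}$ is not planar.
\end{proof}

\subsection{The orders are compatible}
Let $H$ be a class, contained in the child $B'$. The tails that start in $H$ are ordered by $Z^*$. The legs along which they start contain stems of $B'$, so a faithful order for $B'$ orders them too.

\begin{lem}\label{compat}
These two orders agree on which pairs at distance more than $cR$ alternate.
\end{lem}

\begin{proof}
Since $J$ has bounded complexity, there is $s\in[\ell-O(\sigma),\ell-\sigma]$ with the following properties. The components of $\{h'\ge s\}$ and $\{h'\ge s-10\sigma\}$ that contain $H$ contain the same blobs, and no ties merge between these heights. Let $H^+$ be the first of these components. Our tails contain stems of $H^+$, and $J$ meets the band of $H^+$ only in stems of $H^+$. We show that $Z^*$ is $cR$-faithful for $H^+$.

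Let $\{x,x'\}$ and $\{y,z\}$ be pairs of tails at distance more than $cR$. Delete the anchors near them. Add their segments in the band of $H^+$ to $J$, attach the upper ends through $H^+$, and attach the lower ends along the tails. Tails consist of $O(1)$ good paths, so this needs no blobs below that band. Include the terminal ports and their witnesses, and extend $\phi$. The new graph is a sample for $B$, and it contains a sample for $H^+$, whose order is faithful.

If the four tails reach the boundary of the cut disc disjointly, then by planarity their order around $H^+$ is that of their terminals. The first observation finishes this case.

Otherwise two tails of the same pair merge, say $y$ and $z$. Then $y,z$ are joined below the band of $H^+$ by a path disjoint from one that joins $x,x'$. So the pairs do not alternate around $H^+$. They do not alternate on $Z^*$ either. If $y,z$ merge through a tie, this follows from the second observation. If not, they contain a chord far below $H$, and we apply Lemma~\ref{obst}(i) to this chord and $H\cup x\cup x'$.

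The same argument applies with $B'$ in place of $B$, with $F'$ in place of $F$, and with $J=\emptyset$. So the second order is $cR$-faithful for $H^+$ as well.
\end{proof}

\subsection{Assembling the drawing}
Map $B^\circ-B^*$ onto $T$, moving points by $O(t)$. Put every vertex of $B^*$ with $h'\le\ell$ at the position of its terminal. It remains to draw the bodies, with curves from their boundary vertices to the terminals of these, and one chord for each remaining edge.

More generally, a \emph{system} is a set of bodies and chords. Each of its tails has a \emph{pin} on $Z^*$ at its terminal, with ties in the order broken arbitrarily. In a drawing of a system, each tail is a curve to its pin. For the purposes of \eqref{bound} this curve counts as one point, its \emph{label}, which is the vertex at which the tail starts. Labels are within $O(R)$ of their terminals. Since $D\gg R$, curves whose terminals are $O(R)$ apart in $X$ may cross freely.

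We shall create auxiliary chords labelled entirely by a vertex $v$ with $h'(v)=\ell$. The link of such a chord starts on the tail of $v$ and has height at most $\ell-19\kappa$. We prove that every system has a drawing satisfying \eqref{bound} with $h'$ in place of $h$. This suffices because $h'\le h$. The induction is on the number of bodies, and then on the number of chords. If there are no bodies, draw the chords as straight segments. By Lemma~\ref{obst}(i), chords that cross are $O(R)$ apart.

\stage{Splitting along a chord.}
A chord is \emph{deep} if its link has height at most $\ell-20\kappa$. Any other chord has its link in a class. Call a chord $\gamma$, not necessarily in the system, \emph{free} if it is deep or its class contains no body of the system. The terminals of a free chord cut $Z^*$ into arcs $I_1,I_2$. By Lemma~\ref{obst}(i), we can assign each body to one arc so that each of its pins in the other arc is of one of two kinds. Either the pin is at $\delta$-distance $O(R)$ from an end of $\gamma$, or its tail comes within $\kappa/2$ of $\gamma$. Pins of the first kind can be moved across that end by free crossings.

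Let system $i$ consist of the bodies assigned to $I_i$, the chords with a pin in $I_i$, and some auxiliary chords. There is one auxiliary chord for each pin of the second kind in $I_i$. It links the tail of that pin to a tail of $\gamma$, and its link has the required height because $\gamma$ is free.

Given drawings of both systems, put them side by side, and join the corresponding loose ends in a strip between them. All curves in the strip have labels within $O(R)$ of $\gamma$, so we obtain a drawing of the whole system. The induction applies if both systems have bodies, or if the one with all the bodies has lost a chord. If $\gamma$ belongs to the system, we may give it to either side. We may therefore assume that
\begin{equation}\label{nofree}
\parbox{0.85\textwidth}{\emph{no chord of the system is free, and every deep chord cuts off an arc in which all pins are within distance $O(R)$ of that chord.}}
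\end{equation}

\stage{Splitting between classes.}
Suppose that two classes contain bodies of the system. Define $\delta'\le\delta$ like $\delta$, but from the pins of the system only. Bodies in different classes do not $cR$-conflict with respect to $\delta'$. Indeed, by \eqref{nofree}, tails of theirs that end in different arcs of such a conflict could come within $\kappa$ of each other only above height $\ell-21\kappa$. They would then belong to the same body, and we may count these initial parts to the body. So we would have one of the configurations excluded in Lemma~\ref{obst}.

Lemma~\ref{cut} now cuts $Z^*$ into two arcs, each with at least one body, such that all misplaced pins of bodies can be moved across an end by free crossings. Draw the two systems by induction, each with the chords that have a pin in its arc. Chords with a pin in both arcs are joined in a strip. Two of them have to cross there only if their pins alternate, and then the crossing is free.

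\stage{A single class.}
Finally, let all bodies and links lie in one class, inside the child $B'$. Take a drawing of $B'$. Keep the images of the bodies and links, and draw each tail along the image of its leg, up to the port of $B'$. A point $w$ used in this way for a label $v$ satisfies
\[
d(v,w)\le2\bigl(h'(v)-h'(w)\bigr).
\]
For an auxiliary chord this holds because $d(v,w)\le\ell-h'(w)+2\kappa$ and $\ell-h'(w)\ge19\kappa$. Hence \eqref{bound} passes to the labels \emph{with the same $D$}. By Lemmas~\ref{compat} and~\ref{close}, a reflection if necessary and free crossings bring the pins into the order $Z^*$. This proves Proposition~\ref{step}.\qed

\medskip
Only the last paragraph used the children. With $F'=F$, $J=\emptyset$ and $2R$ in place of $\ell$, the same proof gives the following, since a single class can now be drawn arbitrarily.

\begin{lem}\label{last}
If the stems of $B$ are rooted and every component of $\{h\ge R\}$ in $B$ has $d'$-diameter at most $D$, then $B$ is drawable.\qed
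\end{lem}

\section{Separating paths with a free end}\label{sec:fence}

Let $F$ be connected, and let $P\subseteq F'$ be a path from a point, its \emph{tip}, to a point $p\in F$. A \emph{return path} for $P$ and a child $B'$ is a path in $A_{B'}$ from the tip to some $q\in F$ with $d(p,q)\ge R$. It may come within $3\rho$ of $P$ only within $O(\rho)$ of the tip, and within $3\rho$ of $F$ only on a final leg. In the next lemma $R$ may be any number with $R\gg\Lambda$.

\begin{lem}\label{fence}
Let $Q$ be a path in $B$ of height at least $R$ whose ends $a,b$ have feet at distance at least $R^2$. Let $Y$ be the component of $\{h\ge10\Lambda\}$ that contains $Q$. Suppose that
\begin{equation}\label{cont}
\text{points of $Y$ at distance at most $10\Lambda$ have their feet at distance at most $R$.}
\end{equation}
Then there is a step to a set $F'$ that comes within $O(\rho)$ of $Q$. It consists of $F$, one or two $\rho$-good paths to $F$, and possibly a geodesic of length $O(\ell)$ from one of their tips. For every child, these paths have return paths with a common final leg.
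\end{lem}

\begin{proof}
Choose a leg for each point, and let $g(x)$ be the distance between the feet of $x$ and $a$. Let $\Phi$ be the union of $\{h\le10\Lambda\}$ and the legs of all $x\in Y$ with $|g(x)-R^2/2|\le R$. By \eqref{cont}, $\Phi$ separates $a$ from $b$. Let $A_0$ be the component of $\{d(\cdot,\Phi)\ge\Lambda\}$ that contains $b$.

For $v\in\partial A_0$, let $\gamma_v$ consist of a shortest path to $\Phi$, its \emph{rung}, followed by a leg in $\Phi$. We order the points of these paths by \emph{level}. Points on rungs are above points on legs, the former are ordered by their distance from $\Phi$, and the latter by height. The leg of $a$ is at least $\Lambda$ from $A_0$ and from all $\gamma_v$.

Let $Q_b$ be the maximal final segment of $Q$ with $g\ge R^2/2+10R$. It lies in $A_0$, far from $\partial A_0$. It has $\Omega(R)$ legs whose feet are pairwise $10R$ apart, and we call them \emph{candidates}. By \eqref{cont} they are pairwise $\Lambda$ apart, and we may take their parts below height $11\Lambda$ to be paths $\gamma_v$. Put $k=1000\rho$, and let $\gamma_v^\circ$ be $\gamma_v$ without its initial segment of length $5k$.

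\stage{Shrinking the side of $b$.}
We maintain a set of \emph{centres} in $\partial A_0$, pairwise $100k$ apart, and a connected set $E\ni a$. Let $A$ be the component of $A_0$ minus the open $k$-balls around the centres that contains $Q_b$. Let $\Gamma$ be the union of $F$ and all $\gamma_v^\circ$ for which $v$ is a centre or lies in $A\cap\partial A_0$. We require that
\begin{itemize}
\item each centre has distance exactly $k$ from $A$ and exactly $10k$ from $E$, and
\item $d(E,A)\ge10k$ and $d(E,\Gamma)\ge10\rho$.
\end{itemize}
Initially there are no centres and $E=\{a\}$.

Suppose that some path from $A$ to $E$ avoids $N_{10\rho}(\Gamma)$ and the $200k$-balls around the centres. Add to $E$ the part of this path from its last point at distance $10k$ from $A$. Make the nearest point of $A$ a new centre; it lies in $\partial A_0$. Then discard the centres whose balls no longer touch the new $A$. Our requirements are preserved, since $A$ and $\Gamma$ only shrink, and the process terminates.

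For a centre $v$, let $W_v$ be the union of three geodesics from $v$: one to $A$, the one to $E$ by which $v$ was chosen, and the first $20k$ of $\gamma_v$. From the first two we remove the last $10\rho$. The second and third geodesic leave $A$ at unit speed. There are never three centres, because their sets $W_v$ would form one class of a $1$-fat $K_{3,3}$. The other class would consist of $A$, $E$, and $F$ with the remainders of the three paths $\gamma_v$.

When the process ends, remove $N_{100\rho}(\Gamma)$ and the $300k$-balls around the centres from $X$, and let $U$ be the component of $a$. It is at least $10\rho$ from $A$ and from the omitted initial parts of the rungs in $\Gamma$. Otherwise we could go up such a rung, staying more than $10\rho$ from $\Gamma$, and the process would continue.

\stage{Covering $\partial U$ by two paths.}
Consider the centres whose $300k$-balls touch $U$, and the points of $\Gamma$ of height at least $k$ at distance $100\rho$ from $U$. Choose a maximal $1000k$-separated set of these, and call its elements \emph{markers}. Then $\partial U$ lies within $O(\rho)$ of $F$ and the markers.

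A marker $w$ that is not a centre lies on some $\gamma_v$. Let $W_w$ be a short segment of $\gamma_v$ around $w$, together with a shortest path towards $U$ that stops at distance $2$ from $U\cup E$. Every marker now has an upper path $\gamma_w^+$ from $W_w$ to $A$ and a lower path $\gamma_w^-$ from $W_w$ to $F$. Say that $w$ \emph{leads to} $w'$ if $W_w\cup\gamma_w^-$ comes within $2\rho$ of $\gamma_{w'}^+\cup W_{w'}$. In that case $w$ is above $w'$.

Among any three markers, one leads to another. Otherwise their sets $W_w$ form one class of a $1$-fat $K_{3,3}$, whose other class consists of $U\cup E$, of $A$ with the upper paths, and of $F$ with the lower paths. By Dilworth's theorem, the markers lie on at most two \emph{chains}. These are descending paths to $F$ that follow the $\gamma_v$, with one jump of length at most $2\rho$ between consecutive markers.

Suppose that the chains come within $\rho$ of each other at height at least $100\rho$, and take the lowest such place. Let $w,w'$ be markers above it on different chains. Then the chain below one of them comes within $2\rho$ of the set $W$ or the upper path of the other. Indeed, otherwise there is a $1$-fat $K_{3,3}$ with classes
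\[
W_w,\quad W_{w'},\quad F\qquad\text{and}\qquad U\cup E,\quad A\cup\gamma_w^+\cup\gamma_{w'}^+,\quad\text{the two linked chains}.
\]
Here $F$ is joined to $U$ by the leg of $a$, and to $A$ by a candidate far from the other parts. So all markers above that place lie on a single chain, with $O(1)$ jumps between consecutive ones. We let the other chain start at its first marker well below that place.

We now have at most two chains, which are $\rho$ apart above height $100\rho$ and pass within $O(\rho)$ of all markers. Straighten them at their jumps by Lemma~\ref{attach}, so that they are $\rho$-good and cross the band of $B$ along stems. Away from their tips they stay more than $10\rho$ from $U$. We add them to $F$. As $Q$ meets $\partial U$, it comes within $O(\rho)$ of a chain.

\stage{Return paths.}
Every child is at least $r-O(\rho)$ from $\partial U$. For a child outside $U$, return from each tip through $U$ and the leg of $a$. For a child inside $U$, return along the upper path of the top marker, through $A$, and down a candidate far from the chains and the centres.

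\stage{The frame.}
Call a chain \emph{tall} if its tip has height at least $c\ell$. At least one chain is tall, and a chain that is not has length $O(\ell)$. If the tip of one tall chain is within a suitable multiple of $\ell$ from another tall chain, join them by a shortest path. This completes $F'$.

Follow the return path through $A$ of the higher tip backwards from $Q_b$, until $h'$ drops to $10\ell$. This happens within $O(\ell)$ of a tip, because the chains descend while $A$ and this upper path lie above them. The component of $\{h'\ge10\ell\}$ that we have traversed is a blob. A leg from the point reached is a tie, and twenty candidates far from the chains are its anchors.

Suppose that there is a second tall chain and that we added no connecting path. Its return path through $A$ rises to $h'=10\ell$ near its tip. After it last does so, it either enters the first blob or drops to $h'=10\ell$ near the other chain. Add a tie to the first blob, or a second blob with two ties, accordingly. Blobs or ties that come close to each other are merged by attaching.

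Let $T$ consist of the tall chains above their ports and the connecting path, without dangling ends; these have length $O(\ell)$. Complete the graph to a sample $J$. Each tall chain now leads from its own port to the anchors or to the other chain, so $J$ is $2$-connected. Near the foot of a tie, $F'$ consists of one chain, or of two tips and the path between them. This gives (S1)--(S4).
\end{proof}

\section{Proof of Theorem~\ref{draw}}\label{sec:proof}

\subsection{The induction}
Let $F$ be connected, let $o\in F$, and fix a tree of shortest paths to $o$ in $X$. Let $B$ be a component of $\{h\ge r\}$. A point is \emph{safe} if its path to $o$ lies in $A_B$. Put $M(x)=3M$ for safe points $x\ne o$, and $M(x)=M$ otherwise. We call $(F,B)$ \emph{closed} if the following hold.
\begin{enumerate}[label=(C\arabic*)]
\item For every point $z$, all $x\in F$ with $d(x,z)>M(x)$ lie in one component of $A_B-N_\rho(z)$.
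\item Every point of $F$ is joined in $F$ to a safe point by at most two $\rho$-good paths.
\end{enumerate}
In that case the stems of $B$ are rooted, and so are those of its subsets considered in Proposition~\ref{step}.

\begin{prop}\label{ind}
Let $(F,B)$ be closed. Suppose that every connected set at distance at least $R$ from $F$ whose boundary has diameter at most $3R^2$ has $d'$-diameter at most $D$. Then $B$ is drawable.
\end{prop}

\begin{proof}
We use induction on the size of $B$. Unless Lemma~\ref{last} applies, we pass to a set $F'$ that comes within $2\sigma$ of $B$ and forms a closed pair with every child. The hypothesis on $d'$ is inherited, and Proposition~\ref{step} finishes the proof.

\stage{Case 1: some $p\in F$ is not safe.}
Let $V$ be its path to $o$, and put $F'=F\cup V$. All new points are safe for the children. Let $x\in V$ with $d(x,z)>3M$. As $V$ is geodesic, $N_\rho(z)$ meets it on at most one side of $x$. So $x$ can follow $V$ to one of $p,o$ that is more than $M$ from $z$. This proves (C1).

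We get from $F$ to $F'$ in several steps. Add the maximal subpaths of $V$ in $B$ one at a time, and then the rest of $V$. Each such subpath is joined to $F$ at both ends by legs of length $r$, which stay $r/2$ away from all later children. The argument just given therefore shows that all stems occurring on the way are rooted. For a subpath of length at most $R$, and for the last step, take $J=\emptyset$. A longer subpath lies in a single current component, apart from end segments of length $O(r)$. There we take for $T$ its middle part with a stem at either end, and for $J$ a gate containing $T$. In the other components we take $J=\emptyset$.

\stage{Case 2: all points of $F$ are safe, and $B$ contains a path $Q$ of height at least $R$ whose ends have feet at least $R^2$ apart.}
If \eqref{cont} holds, apply Lemma~\ref{fence}. Otherwise there are two points of $Y$ at distance at most $10\Lambda$ whose feet are more than $R$ apart. Their legs and a geodesic between them yield, by Lemma~\ref{attach} at a large multiple of the scale $\rho$, a good path between these feet. Add it to $F$, and let $J$ be a gate containing its upper part. Each half of this path is a return path for the other half.

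Condition (C2) is clear. For (C1), let $x$ be a point with $d(x,z)>M-O(\ell)$ on a new path $P$ with foot $p$, and let a return path end in $q$. If $h(z)>\rho$, then $N_\rho(z)$ misses the connected set $F$. It blocks at most one of the two routes from $x$, down $P$ or through the tip and the return path. If $h(z)\le\rho$, then $N_\rho(z)$ meets these routes only near $p$ or near $q$. Since $d(p,q)\ge R$, the point $x$ reaches one of $p,q$ that is more than $3M$ from $z$. The remaining new points are within $O(\ell)$ of a tip.

\stage{Case 3: there is no such path $Q$.}
Every component of $\{h\ge R\}$ in $B$ has a boundary of diameter at most $3R^2$, so Lemma~\ref{last} applies.
\end{proof}

\subsection{Starting the induction}
We use Proposition~\ref{ind} with two values of $M$. Choose
\[
M_1=\Lambda,\qquad R(M_1)^2\ll R_0,\qquad M_2=3R_0^2,\qquad R(M_2)^2\ll S\ll D .
\]
Fix a point $o_0$, and let $f_0=d(\cdot,o_0)$. A component of $\{f_0\ge iS\}$, where $i\in\mathbb N$, is \emph{narrow} if its boundary has diameter at most $100S$. In particular $X$ is narrow. The \emph{torso} of a narrow set $N$ is what remains when we remove the interiors of the narrow sets properly contained in $N$.

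Fix $N$. Let $d'$ be the path pseudometric in which everything more than $1$ from its torso has length zero. A path that leaves the torso returns within $100S$ of where it left. So $d=O(S)(d'+1)$ on the $100S$-neighbourhood of the torso.

\begin{lem}\label{torso}
There is a map from $X$ to the sphere under which colliding points have $d'$-distance $O(D)$.
\end{lem}

\begin{proof}
If all components in $N$ at the next level are narrow, then $X$ has $d'$-diameter $O(S)$. So let $N'$ be one that is not, and let $a,b\in\partial N'$ with $d(a,b)>100S$. Let $o$ be the midpoint of a geodesic from $a$ to $b$. Some $a$--$b$ path $Q$ avoids $N_S(o)$. Indeed, if the route along shortest paths through $o_0$ comes within $S$ of $o$, then $o$ is more than $40S$ below $N'$, and we take a path in $N'$.

Let $H$ be a connected set whose boundary has diameter at most $S/10$. We claim that
\begin{equation}\label{big}
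\parbox{0.85\textwidth}{\emph{either $H$ has $d'$-diameter $O(S)$, or it contains each of $a,b$ that is more than $10S$ from $\partial H$.}}
\end{equation}
Suppose that $b\notin H$ is that far from $\partial H$. Consider the side of $\partial H$ that does not contain $o_0$. All shortest paths from it to $o_0$ pass through $\partial H$, so it consists of a set within $O(S)$ of $\partial H$ and narrow sets attached to that set. If this side is $H$, then none of these narrow sets contains $N$, because $b\notin H$. So each has $d'$-diameter $O(S)$. If it is the other side, then one of them contains $N'$ and hence $N$. So $H$ lies outside $N$. This proves \eqref{big}.

In the second case of \eqref{big}, $H$ contains at least one of $a,b$, and so it contains $Q$ unless $Q$ meets $\partial H$. Also $o\in H$, unless $o$ is within $\operatorname{diam}\partial H$ of $\partial H$, since $o$ lies on a geodesic from $a$ to $b$.

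Put $F=N_{R_0^2}(o)$. The feet of $a$ and $b$ are at least $2R_0^2$ apart. Define $Y$ as in Lemma~\ref{fence}, with $R=R_0$.

Suppose first that \eqref{cont} fails. Extend the two offending legs to $o$. Together with a geodesic between their tops, they yield a $\rho$-good cycle $C$ that passes within $O(\Lambda)$ of $Y$ and contains a point at depth at least $R_0/3$ in $F$. With $M=M_1$ and a root on $C$, the cycle forms a closed pair with each of its children. Let $H$ be as in the hypothesis of Proposition~\ref{ind}, and suppose that the second case of \eqref{big} holds. If $\partial H$ misses $Y$, then $Y\subseteq H$. Otherwise $H$ contains $o$ and the deep point of $C$. Both contradict $d(H,C)\ge R(M_1)$. So the children are drawable, and Proposition~\ref{step} for a first step gives the map.

Now suppose that \eqref{cont} holds, and take $M=M_2$. Let $B$ be the component of $\{h\ge r\}$ that contains $Q$. The pair $(F,B)$ is closed because $F$ is a ball of radius $M/3$. Apply Lemma~\ref{fence}; here (S4) holds as all stems are within $O(M)$ of each other. The children form closed pairs with $F'$ as in Case~2 above, with one change. If $h(z)\le\rho$, then no point of $F$ is more than $M$ from $z$, and the new points are joined to each other through their return paths.

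The set $F'$ contains $o$ and comes within $O(\rho)$ of $Q$. As $\partial H$ cannot both meet $Q$ and be near $o$, \eqref{big} gives the hypothesis of Proposition~\ref{ind}. So the children are drawable, and hence so is $B$. For the same reason, the other components of $\{h\ge r\}$ have $d'$-diameter $O(S)$. Thus $X-B$ has $d'$-diameter $O(S)$. We map it to a point outside the disc and join this point to the ports.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{draw}]
For each narrow set $N\ne X$, choose $c_N\in\partial N$ and shortest paths from $c_N$ to all points of $\partial N$. Apply Lemma~\ref{torso} to every torso, and restrict the map to that torso and the paths chosen for its boundary sets. This gives a map onto a planar graph under which colliding points have distance $O(SD)$ in $X$.

Take these planar graphs to be disjoint, and join the two images of each $c_N$ by a new edge. The torsos are arranged in a tree, so the resulting graph is planar. At every $x\in\partial N$, connect the two maps by running along the image of the path from $x$ to $c_N$, along the new edge, and back along the other image of that path. We obtain a continuous map from $X$ to a planar graph under which colliding points have distance $O(SD)$.
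\end{proof}

\section{Further comments}\label{sec:comments}

We have made no attempt to keep the constant in Theorem~\ref{main1} small. Local finiteness enters only in the passage from finite to infinite graphs, where we need finite contractions that preserve the distances in a given ball. We do not prove Conjecture~\ref{conj} for infinite graphs with vertices of infinite degree.

It would be interesting to know whether the fat minor conjecture holds for $K_5$ alone or for $K_{3,3}$ alone. The second case looks closer to our methods, since Section~\ref{sec:fence} excludes only $K_{3,3}$, and $K_5$ is used directly only in Section~\ref{sec:sides}.

\end{document}
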